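\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}

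\begin{document}
\title[Versal deformations of $F$-pure rings]{Frobenius liftings on versal deformations of $F$-pure singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a quasi-Gorenstein $F$-pure algebra of finite type over a perfect field of characteristic $p>0$. We prove that every versal deformation ring of $R$ carries a lifting of Frobenius modulo $p^2$. If the versal base is normal, then both the base and the total space are $F$-pure. If the base is a complete intersection that is regular in codimension three, then it is smooth. Reduction modulo $p$ gives the latter statement for isolated Gorenstein canonical singularities and for klt Fano varieties over $\CC$.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a finitely generated algebra over a perfect field $k$ of characteristic $p>0$. The deformation problem for $F$-singularities asks which properties of the Frobenius map of $R$ are inherited by a flat family with special fiber $R$. For families with one parameter much is known. $F$-purity deforms in Gorenstein rings \cite{Fed83} and in $\mathbb{Q}$-Gorenstein rings \cite{PS23}, but not in general \cite{Fed83, Sin99}. Ma and Quy proved that $F$-fullness and $F$-anti-nilpotency deform \cite{MQ18}. Schwede and Simpson recently showed that $F$-injectivity does not \cite{SS26}.

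In this paper we consider the \emph{versal} deformation of $R$, from which all other deformations are induced. Its base is determined by $R$ up to smooth factors, and it may be singular. Vakil's ``Murphy's law'' says that every singularity of finite type over $\ZZ$ occurs in this way, already for isolated normal Cohen--Macaulay threefold singularities \cite{Vak06}. The base can be reducible or nonreduced even when $R$ is Gorenstein and toric \cite{Alt97}, and the same happens on K-moduli of Fano varieties \cite{KP21, Pet22}. We show that for quasi-Gorenstein rings, $F$-purity of the special fiber nevertheless imposes a very strong condition on the base.

We allow $R$ to be graded, and then consider graded deformations (see section 2). Thus the results apply to isolated singularities and to homogeneous coordinate rings. We write $W=W(k)$ for the ring of Witt vectors and $W_2(-)$ for Witt vectors of length two. Our main results are the following.

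\begin{theorem}[Theorem \ref{main}]\label{A}
Let $R$ be quasi-Gorenstein and $F$-pure, let $\Lambda$ be a versal deformation ring of $R$ over $W$, and set $S=\Lambda/p\Lambda$. Then the projection $\Lambda\to S$ lifts to a $W$-algebra map $\Lambda\to W_2(S)$. In particular, the Frobenius of $S$ lifts to an endomorphism of $\Lambda/p^2\Lambda$.
\end{theorem}

\begin{theorem}[Theorems \ref{pure}, \ref{ci} and \ref{cone}]\label{B}
In the situation of Theorem \ref{A} we have:
\begin{enumerate}
\item If $S$ is normal, then $S$ and the total space of the versal family over $S$ are $F$-pure.
\item If $S$ is a complete intersection that is regular in codimension three, then $S$ is regular.
\item If $S$ is, up to a smooth factor, the completed cone over a smooth polarized variety $(Y,L)$, then $H^j(Y,\Omega^i_Y\otimes L^t)=0$ for all $i\ge0$ and $j,t>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Theorem \ref{zero}]\label{C}
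Statements \textup{(2)} and \textup{(3)} hold for the versal deformation ring of an isolated Gorenstein canonical singularity over $\CC$. They also hold for the versal $\mathbb{Q}$-Gorenstein deformation ring of a klt Fano variety over $\CC$.
\end{theorem}

For instance, none of these deformation spaces is an ordinary double point of dimension at least four. Nor is any of them the Pl\"ucker cone over a Grassmannian other than projective space. So Murphy's law fails for them, and the excluded singularities include some that are factorial, Gorenstein and terminal.

The closest earlier work is that of Achinger and Zdanowicz \cite{AZ21}. Zdanowicz attached a canonical lifting modulo $p^2$ to every Frobenius splitting \cite{Zda18}. In \cite{AZ21} this is carried out in families. The result is a Frobenius lifting on the deformation space of a smooth $F$-split projective variety with trivial canonical bundle, provided that the deformation functor is pro-representable and flat over $W_2(k)$. We use their idea in section 4. Theorem \ref{A} assumes neither smoothness of the fibers, nor flatness of $\Lambda$, nor pro-representability. It applies to Stanley--Reisner degenerations of Calabi--Yau varieties, and so gives Frobenius liftings at boundary points of moduli, a possibility raised in the introduction of \cite{AZ21}.

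The other ingredient is that Frobenius splittings of $R$ extend over every Artinian base of characteristic $p$. We deduce this from the $F$-fullness of \cite{MQ18}, by way of a base change theorem of Koll\'ar and Kov\'acs \cite{KK20}. The passage from Theorem \ref{A} to Theorem \ref{B} follows known arguments about Frobenius liftings, which we credit where they are used.

We do not classify the versal bases that occur, and the method says nothing about their generically nonreduced components (Remark \ref{limits}).

\section{Definitions and basic properties}

\subsection{Frobenius actions}
Let $T$ be a Noetherian ring of characteristic $p$. A \emph{Frobenius action} on a $T$-module $M$ is a $T$-linear map $M\to F_*M$. It induces Frobenius actions on the localizations, the exterior powers and the local cohomology modules of $M$.

Following \cite{MQ18}, a local ring $(T,\fn)$ is \emph{$F$-full} if, for every $i$, the image of the natural Frobenius action generates $H^i_\fn(T)$ as a $T$-module. The same then holds for each iterate of the action. $F$-pure local rings are $F$-full, by \cite[Theorem 1.1]{Ma14} and \cite[Lemma 2.1]{MQ18}. A local ring $(T,\fn)$ of dimension $d$ is \emph{quasi-Gorenstein} if $H^d_\fn(T)$ is the injective hull of $T/\fn$. For nonlocal rings, both conditions are imposed at every maximal ideal.

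\subsection{Versal deformations}
Fix an abelian group $\Gamma$ without $p$-torsion, possibly $\Gamma=0$. Let $R$ be a finitely generated $\Gamma$-graded $k$-algebra. Let $\mathbf{Art}$ be the category of Artinian local $W$-algebras with residue field $k$. A \emph{deformation} of $R$ over $A\in\mathbf{Art}$ is a flat $\Gamma$-graded $A$-algebra $B$, with $A$ in degree zero, together with a graded isomorphism $B\otimes_Ak\cong R$.

Let $\Lambda$ be a complete Noetherian local $W$-algebra with residue field $k$. A \emph{formal deformation} $\cR$ over $\Lambda$ is a compatible system of deformations over the rings $\Lambda/\fm_\Lambda^n$. A local $W$-algebra map $g\colon\Lambda\to A$ then gives a deformation $g^*\cR$ over $A$.

\begin{definition}
We call $\cR$ \emph{versal}, and $\Lambda$ a \emph{versal deformation ring}, if the following holds. Let $A_1\to A$ be a surjection in $\mathbf{Art}$ and let $B_1$ be a deformation over $A_1$. Then every pair
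$$g\colon\Lambda\to A,\qquad \alpha\colon g^*\cR\xrightarrow{\sim}B_1\otimes_{A_1}A$$
lifts to a pair $g_1\colon\Lambda\to A_1$, $\alpha_1\colon g_1^*\cR\xrightarrow{\sim}B_1$.
\end{definition}

A versal deformation exists whenever the space $T^1(R)_0$ of graded first order deformations is finite dimensional, and $\Lambda$ is unique up to adjoining power series variables \cite{Sch68, Stacks}. The same definitions apply over $\CC$ in place of $W$.

\begin{example}
Versal deformations exist in the following cases.
\begin{enumerate}
\item $\Gamma=0$ and $R$ has isolated singularities.
\item $\Gamma=\ZZ$ and $R$ is positively graded with $R_0=k$. Here one can take for $\Lambda$ the completed local ring at $[R]$ of the graded Hilbert scheme of \cite{HS04} over $W$. Stanley--Reisner rings of spheres are Gorenstein $F$-pure rings of this kind.
\end{enumerate}
\end{example}

\subsection{Cartier liftings}
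For an $F$-finite ring $T$, the module $\Omega_T=\Omega_{T/\mathbb{F}_p}$ is finitely generated, and its formation commutes with completion. We write $\Omega^i_T=\bigwedge^i\Omega_T$. If $T$ is normal, $\Omega_T^{[i]}$ denotes the reflexive hull of $\Omega_T^i$. The inverse Cartier operator is the additive map
$$C^{-1}\colon\Omega_T\to\Omega_T/dT,\qquad b\,da\mapsto b^pa^{p-1}da .$$

\begin{definition}
A \emph{Cartier lifting} on $T$ is a Frobenius action $\xi$ on $\Omega_T$ that reduces to $C^{-1}$ modulo $dT$.
\end{definition}

It suffices to check this condition on generators of $\Omega_T$, so Cartier liftings localize. The next lemma is the argument of \cite{MS87, BTLM97}; see also \cite{Zda18}.

\begin{lemma}\label{split}
Let $T$ be an $F$-finite normal domain with fraction field $K$. Let $\xi$ be a Cartier lifting on $K$ that preserves $\Omega_{T_\fq}\subseteq\Omega_K$ for every height one prime $\fq$. Then $\xi$ induces split injections $\Omega_T^{[i]}\to F_*\Omega_T^{[i]}$ for all $i\ge0$. In particular, $T$ is $F$-pure and $\xi$ acts injectively on every local cohomology module of $\Omega_T^{[i]}$.
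\end{lemma}

\begin{proof}
Let $U\subseteq\Spec T$ be the regular locus. Locally $U$ has a $p$-basis. Hence $\Omega_U$ is locally free, say of rank $n$, and we have the Cartier operator $C\colon F_*\Omega_U^n\to\Omega_U^n$. The hypothesis shows that $\xi$ acts on each $\Omega_U^i$. On $\Omega^n_U$ we have $C\circ\xi=\mathrm{id}$, since $\xi$ agrees with $C^{-1}$ modulo exact forms.

The pairing $\Omega^i_U\times\Omega_U^{n-i}\to\Omega_U^n$ is perfect. So we can define a linear map $\rho\colon F_*\Omega_U^i\to\Omega^i_U$ by
$$\rho(\alpha)\wedge\beta=C(\alpha\wedge\xi(\beta))\qquad(\beta\in\Omega_U^{n-i}).$$
Then $\rho\circ\xi=\mathrm{id}$. Taking sections over $U$ proves the lemma. For $i=0$ the map $\xi$ is the Frobenius of $T$.
\end{proof}

\section{On relative splittings}

In this section $(A,\fm_A)\in\mathbf{Art}$ has characteristic $p$, and $B$ is a deformation of $R$ over $A$. Set $B'=B\otimes_{A,F}A$. It is graded through the first factor and is a flat $A$-algebra through the second. Its closed fiber $R'$ is isomorphic to $R$ as a ring, because $k$ is perfect. The relative Frobenius
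$$B'\to B,\qquad b\otimes a\mapsto ab^p,$$
is a finite map of $A$-algebras and a homeomorphism on spectra.

\begin{definition}
A \emph{relative splitting} of $B$ is a $B'$-linear map $\sigma\colon B\to B'$ such that $\sigma(1)=1$, $\sigma(B_{p\gamma})\subseteq B'_\gamma$ for all $\gamma\in\Gamma$, and $\sigma(B_\gamma)=0$ for $\gamma\notin p\Gamma$.
\end{definition}

The conditions on degrees can always be arranged. Suppose that $\tau\colon B\to B'$ is $B'$-linear with $\tau(1)=1$. Send $b\in B_{p\gamma}$ to the component of $\tau(b)$ of degree $\gamma$, and send the remaining graded pieces to zero. This is a relative splitting, which we call the \emph{homogeneous part} of $\tau$. In particular, if $R$ is $F$-pure, then it has a relative splitting over $A=k$.

The following lemma is due to Koll\'ar and Kov\'acs \cite{KK20}. We include the short proof, since it is the place where fullness enters.

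\begin{lemma}\label{flat}
Suppose that $R$ is $F$-full, and let $\fn$ be a maximal ideal of $B$. Then $H^i_\fn(B)$ is a free $A$-module and $H^i_\fn(B)\otimes_Ak\cong H^i_\fn(R)$ for all $i$. The same holds for $B'$ and $R'$.
\end{lemma}

\begin{proof}
Choose $e$ with $\fm_A^{[p^e]}=0$. Raising to the power $p^e$ gives a ring map $R\to B$ whose composite with $B\to R$ is $F^e$. So the image of $H^i_\fn(B)\to H^i_\fn(R)$ is a submodule containing $F^e(H^i_\fn(R))$. By fullness this map is surjective.

For a finitely generated $A$-module $M$, put $h^i(M)=H^i_\fn(B\otimes_AM)$. Since $B$ is flat, short exact sequences of $A$-modules give long exact sequences. The natural map $h^i(A)\otimes_AM\to h^i(M)$ is surjective for $M=k$, hence for all $M$ by induction on the length. Thus every $h^i$ preserves surjections, and therefore every $h^i$ is exact. It follows that $h^i(M)\cong h^i(A)\otimes_AM$ and that $h^i(A)$ is flat. Flat modules over $A$ are free. The proof for $B'$ is the same.
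\end{proof}

\begin{proposition}\label{extend}
Suppose that $R$ is quasi-Gorenstein and $F$-full. Let $J\subsetneq A$ be an ideal. Then every relative splitting of $B/JB$ over $A/J$ lifts to a relative splitting of $B$.
\end{proposition}

\begin{proof}
It is enough to show that
\begin{equation}\label{res}
\Hom_{B'}(B,B')\to\Hom_{B'}(B,B'/JB')
\end{equation}
is surjective. Indeed, if $\tau$ lifts the given splitting, then $\tau(1)\in1+JB'$ is a unit, and the homogeneous part of $\tau(1)^{-1}\tau$ is the required lift.

We may localize at a maximal ideal $\fn$ of $B'$. Let $d$ be the dimension of this local ring. Let $E_A$ be the injective hull of $k$ over $A$, and set $E=H^d_\fn(B')\otimes_AE_A$.

We claim that $E$ is the injective hull $E_{B'}$ of the residue field of $B'$. By Lemma \ref{flat}, $E$ is a direct sum of copies of $E_A$ as an $A$-module, and
$$(0:_E\fm_A)\cong H^d_\fn(B')\otimes_Ak\cong H^d_\fn(R').$$
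This is the injective hull $E_{R'}$ of the residue field over $R'$, as $R'$ is quasi-Gorenstein. Since $\fm_A$ is nilpotent, $E$ is an essential extension of it, so $E\subseteq E_{B'}$. The annihilator of $\fm_A$ in $E_{B'}$ is also a copy of the indecomposable injective module $E_{R'}$, so it equals $(0:_E\fm_A)$. Thus $E_{B'}$ is an essential extension of $E$ as an $A$-module. But $E$ is injective over $A$, which proves the claim.

For every $B'$-module $N$ we have a natural isomorphism
$$\Hom_{B'}(\Hom_{B'}(B,N),E)\cong B\otimes_{B'}\Hom_{B'}(N,E).$$
Moreover $(0:_EJ)=H^d_\fn(B')\otimes_A(0:_{E_A}J)$ and $B\otimes_{B'}H^d_\fn(B')=H^d_\fn(B)$. So the Matlis dual of \eqref{res} is the map
$$H^d_\fn(B)\otimes_A(0:_{E_A}J)\to H^d_\fn(B)\otimes_AE_A.$$
It is injective because $H^d_\fn(B)$ is free over $A$. Hence \eqref{res} is surjective.
\end{proof}

\section{Frobenius liftings on versal deformation rings}

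Let $\Delta(x,y)=\big((x+y)^p-x^p-y^p\big)/p\in\ZZ[x,y]$. For a ring $B$ of characteristic $p$, the ring $W_2(B)$ is the set $B\times B$ with the operations
$$(b,y)+(c,z)=(b+c,\;y+z-\Delta(b,c)),\qquad (b,y)(c,z)=(bc,\;b^pz+c^py).$$
In this ring $p=(0,1)$. If $A\in\mathbf{Art}$ has characteristic $p$, then $W_2(A)\in\mathbf{Art}$, and the projection $W_2(A)\to A$ to the first coordinate is a surjection in $\mathbf{Art}$.

The following is a form of the canonical lifting of \cite{Zda18, AZ21}. Taking $W_2(A)$ as the base avoids having to assume that $A$ has a flat lifting.

\begin{lemma}\label{canonical}
Let $A\in\mathbf{Art}$ have characteristic $p$, and let $B$ be a deformation over $A$ with a relative splitting $\sigma$. Then there is a deformation $\widetilde B$ over $W_2(A)$ with $\widetilde B\otimes_{W_2(A)}A=B$. Its formation commutes with passing to quotients of $A$.
\end{lemma}

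\begin{proof}
Since $\sigma(b^py)=(b\otimes1)\sigma(y)$, the set $0\times\Ker\sigma$ is an ideal of $W_2(B)$. Let $\widetilde B$ be the quotient. The map $(b,y)\mapsto(b,\sigma(y))$ identifies $\widetilde B$ with $B\times B'$, and the operations become
\begin{align*}
(b,u)+(c,v)&=(b+c,\;u+v-\sigma(\Delta(b,c))),\\
(b,u)(c,v)&=(bc,\;(b\otimes1)v+(c\otimes1)u).
\end{align*}
The structure map $W_2(A)\to\widetilde B$ sends $(a,y)$ to $(a,1\otimes y)$. If $b,c\in B_\gamma$, then $\Delta(b,c)\in B_{p\gamma}$. Hence the sets $B_\gamma\times B'_\gamma$ are subgroups, and they define a $\Gamma$-grading of $\widetilde B$.

Let $I=0\times A\subseteq W_2(A)$. Then $I^2=0$ and $I\cong F_*A$ as an $A$-module, so $I\otimes_AB\cong B'$. The formula $(0,1\otimes y)(b,u)=(0,b\otimes y)$ shows that $I\widetilde B=0\times B'$ and that $I\otimes_AB\to I\widetilde B$ is bijective. Also $\widetilde B/I\widetilde B=B$ is flat over $A$. By the local criterion of flatness, $\widetilde B$ is flat over $W_2(A)$.

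For a quotient $A/J$, functoriality gives a map $\widetilde B\otimes_{W_2(A)}W_2(A/J)\to\widetilde{B/JB}$. It is a map of deformations of $R$, hence an isomorphism.
\end{proof}

From now on $R$ is quasi-Gorenstein and $F$-pure, $\cR$ is a versal deformation of $R$ over $\Lambda$, and $S=\Lambda/p\Lambda$. Put $A_n=S/\fm_S^n$. Let $\pi_n\colon\Lambda\to A_n$ be the projection, and let $B_n=\pi_n^*\cR$. As $R$ is $F$-full, Proposition \ref{extend} gives relative splittings $\sigma_n$ of $B_n$ such that $\sigma_{n+1}$ reduces to $\sigma_n$. We fix such a system.

\begin{theorem}\label{main}
There is a $W$-algebra map
$$s\colon\Lambda\to W_2(S),\qquad s(a)=(\bar a,\delta(a)),$$
where $\bar a$ denotes the image of $a$ in $S$. Moreover:
\begin{enumerate}
\item The formula $a\mapsto a^p+p\,\delta(a)$ defines an endomorphism of $\Lambda/p^2\Lambda$ that lifts the Frobenius of $S$.
\item If $S$ is reduced, then $\Lambda/p^2\Lambda$ is flat over $W_2(k)$.
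\item $S$ has a Cartier lifting, given by $\xi(d\bar a)=\bar a^{p-1}d\bar a+d\delta(a)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\widetilde B_n$ be the deformation over $W_2(A_n)$ attached to $\sigma_n$ by Lemma \ref{canonical}. We construct compatible maps $s_n\colon\Lambda\to W_2(A_n)$ that lift $\pi_n$, together with isomorphisms $\alpha_n\colon s_n^*\cR\to\widetilde B_n$ that reduce to the identity of $B_n$ over $A_n$. For $n=1$, apply versality to $W_2(k)\to k$.

Suppose that $(s_n,\alpha_n)$ is given. Consider
$$P=W_2(A_n)\times_{A_n}A_{n+1},\qquad g=(s_n,\pi_{n+1})\colon\Lambda\to P.$$
A flat $P$-algebra is the fiber product of its base changes to $W_2(A_n)$ and to $A_{n+1}$, taken over its base change to $A_n$. Hence
$$g^*\cR=s_n^*\cR\times_{B_n}B_{n+1},\qquad
\widetilde B_{n+1}\otimes_{W_2(A_{n+1})}P=\widetilde B_n\times_{B_n}B_{n+1}.$$
So $\alpha_n$ and the identity of $B_{n+1}$ glue to an isomorphism between these two deformations. The natural map $W_2(A_{n+1})\to P$ is surjective, and versality gives $(s_{n+1},\alpha_{n+1})$. Now let $s=\varprojlim s_n$. Note that $s(p^2)=0$.

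(1) The map in question is the composite of $s$ with the ring map $W_2(S)\to\Lambda/p^2\Lambda$ that sends $(x,y)$ to $\tilde x^p+p\tilde y$, where $\tilde x,\tilde y$ are arbitrary lifts.

(2) If $pa\in p^2\Lambda$, then $0=s(pa)=(0,\bar a^p)$. As $S$ is reduced, $a\in p\Lambda$. This is the criterion for flatness over $W_2(k)$.

(3) Put $D(a)=\bar a^{p-1}d\bar a+d\delta(a)\in\Omega_S$. Since $s$ is a ring map,
$$\delta(a+b)=\delta(a)+\delta(b)-\Delta(\bar a,\bar b),\qquad \delta(ab)=\bar a^p\delta(b)+\bar b^p\delta(a).$$
We also have $d\Delta(x,y)=(x+y)^{p-1}d(x+y)-x^{p-1}dx-y^{p-1}dy$. Hence $D$ is additive and $D(ab)=\bar a^pD(b)+\bar b^pD(a)$. Being additive, $D$ kills $p\Lambda$. So $D$ is a derivation $S\to F_*\Omega_S$, and the induced map $\Omega_S\to F_*\Omega_S$ is a Cartier lifting.
\end{proof}

\begin{remark}\label{limits}
The formulas for $\delta$ show that a map $s$ exists for every ring of the form $W[[x_1,\dots,x_e]]/I^2$. So Theorem \ref{main} by itself places no restriction on the reduced structure of a generically nonreduced component.
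\end{remark}

\section{Singularities of the versal base}

\subsection{$F$-purity}
We keep the notation of section 4. The \emph{total space} of the versal family over $S$ is $\cB=\varprojlim B_n$.

\begin{theorem}\label{pure}
Let $\fp$ be a minimal prime of $S$ such that $S_\fp$ is a field, and let $T$ be the normalization of $S/\fp$. Suppose that $T$ is unramified over $S/\fp$ at every height one prime of $T$; for example, $S/\fp$ is normal. Then $T$ and $\cB\otimes_ST$ are $F$-pure, and $\Omega^{[i]}_T$ is a direct summand of $F_*\Omega^{[i]}_T$ for every $i$.
\end{theorem}

\begin{proof}
The Cartier lifting $\xi$ of Theorem \ref{main} localizes to $K=S_\fp$, which is the fraction field of $T$. Let $\fq$ be a height one prime of $T$. By hypothesis, $\Omega_{T_\fq}\subseteq\Omega_K$ is generated by the image of $\Omega_S$. Hence it is preserved by $\xi$. Lemma \ref{split} gives the statements about $T$.

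Since $S$ is $F$-finite, $\cB\otimes_{S,F}S=\varprojlim B_n'$. So $\varprojlim\sigma_n$ splits the relative Frobenius of $\cB$ over $S$. Put $\cB_T=\cB\otimes_ST$. The Frobenius of $\cB_T$ factors as
$$\cB_T\to\cB_T\otimes_{T,F}T\to\cB_T.$$
The first map is a base change of the Frobenius of $T$. The second is a base change of the relative Frobenius of $\cB$. Both split, so $\cB_T$ is $F$-pure.
\end{proof}

\subsection{Complete intersections and cones}
Zdanowicz proved that ordinary double points of dimension at least four have no Frobenius lifting \cite{Zda18}. This was extended to reductions of isolated rational hypersurface singularities by Kawakami and Witaszek \cite{KW24}, and isolated complete intersections are treated by Kawakami and Takamatsu \cite{KT26}. We need a statement of this kind at nonclosed points, where the residue field is imperfect, so we give a proof.

\begin{theorem}\label{ci}
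Let $\fq$ be a prime of $S$. If $S_\fq$ is a complete intersection that is regular in codimension three, then $S_\fq$ is regular.
\end{theorem}

\begin{proof}
Suppose not, and localize at a minimal prime of the singular locus. We get a normal local complete intersection $(T,\fn)$ of dimension $d\ge4$ with an isolated singularity. It has a Cartier lifting $\xi$ by Theorem \ref{main}. By Lemma \ref{split}, $\xi$ acts injectively on all the modules $H^j_\fn(\Omega_T^{[i]})$. The Frobenius action $\xi$ and this injectivity pass to the completion. So we may assume that
$$T=Q/(f_1,\dots,f_c),\qquad Q=\kappa[[x_1,\dots,x_e]],\qquad f_i\in(x)^2,\qquad c=e-d\ge1.$$

Let $t_1,\dots,t_r$ be a $p$-basis of $\kappa$. The module $G=\Omega_Q\otimes_QT$ is free on the $dx_i$ and $dt_j$. The conormal sequence
\begin{equation}\label{conormal}
0\to T^c\to G\to\Omega_T\to0
\end{equation}
is exact, and it is locally split on the punctured spectrum. So $\Omega_T$ has depth at least $d-1$ and is reflexive. Put $E=H^d_\fn(T)$ and
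$$M=H^{d-1}_\fn(\Omega_T)=\Ker(E^c\to E\otimes_TG).$$
This is the Matlis dual of the cokernel of the Jacobian map $G^*\to T^c$, so it has finite length. For $a\in\fn$ and $y\in M$ we have $\xi^m(ay)=a^{p^m}\xi^m(y)=0$ for $m\gg0$. Since $\xi$ is injective, $\fn M=0$.

It follows that the image of $G^*\to T^c$ is exactly $\fn T^c$. The derivatives $\partial f_i/\partial t_j$ lie in $\fn^2$. Hence $(\fn/\fn^2)^c$, which has dimension $ce$, is spanned by the $e$ vectors $(\partial f_1/\partial x_i,\dots,\partial f_c/\partial x_i)$. Therefore $c=1$, and the quadratic part $q$ of $f=f_1$ has an invertible Hessian matrix. Moreover $M$ is the socle of $E$.

The coefficients of $df$ generate $\fn$, which has depth $d$. So the Koszul complex $\bigwedge^\bullet G$ with differential $df\wedge-$ is exact in degrees less than $d$. This gives an exact sequence
\begin{equation}\label{two}
0\to\Omega_T\xrightarrow{\,df\wedge\,}\textstyle\bigwedge^2G\to\Omega_T^2\to0.
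\end{equation}
Thus $\Omega^2_T$ has depth at least $d-2\ge2$, so it is reflexive, and $H^{d-2}_\fn(\Omega^2_T)\cong M$.

Lift $\xi$ to a Frobenius action on the free module $G$. By \eqref{conormal}, $\xi(df)=g\,df$ for some $g\in T$, and $\xi$ acts on $M\subseteq E$ as $gF$. By \eqref{two}, the action on $H^{d-2}_\fn(\Omega_T^2)\cong M$ is $g\xi$. This action is injective and $\fn M=0$, so $g$ is a unit. We conclude that the natural Frobenius action $F$ preserves the socle of $E$.

Identify $E$ with the annihilator of $f$ in $H^e_{(x)}(Q)$. The socle is generated by $[1/(x_1\cdots x_e)]$, and $F$ sends this class to $[f^{p-1}/(x_1\cdots x_e)^p]$. Hence
$$f^{p-1}\in\big(x_1^p,\dots,x_e^p,(x_1\cdots x_e)^{p-1}\big).$$
Taking the component of degree $2(p-1)<e(p-1)$, we get $q^{p-1}\in(x_1^p,\dots,x_e^p)$. This condition is preserved by field extensions and by linear changes of coordinates. Over $\bar\kappa$ we may write $q=x_1x_2+h(x_3,\dots,x_e)$. Then $(x_1x_2)^{p-1}$ occurs in $q^{p-1}$ with coefficient $1$, a contradiction.
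\end{proof}

The next consequence needs no hypothesis on the singularities of $S$. By the rank of a quadratic form we mean the rank of its Hessian matrix.

\begin{corollary}\label{rank}
Suppose that $k$ is algebraically closed and that
$$S=k[[x_1,\dots,x_e]]/(f_1,\dots,f_c),$$
with $c\ge1$ and $f_i\in(x)^2$. Let $q_i$ be the quadratic part of $f_i$. Then some combination $\sum\lambda_iq_i$ with $\lambda\in k^c\setminus\{0\}$ has rank at most $2c+2$.
\end{corollary}

\begin{proof}
Suppose not. The locus in $\mathbb{A}^e$ where $dq_1,\dots,dq_c$ are dependent is then a union, indexed by $\PP^{c-1}$, of linear spaces of codimension at least $2c+3$. So it has codimension at least $c+4$. Passing to initial forms shows that the ideal of $c\times c$ minors of $(\partial f_i/\partial x_j)$ has height at least $c+4$. Every minimal prime of $(f_1,\dots,f_c)$ has height at most $c$. By the Jacobian criterion, $S$ is a complete intersection of codimension $c$ that is regular in codimension three. It is not regular, since $f_i\in(x)^2$. This contradicts Theorem \ref{ci}.
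\end{proof}

\begin{example}
The quasi-Gorenstein hypothesis cannot be dropped, even for strongly $F$-regular rings. On $Y=\PP^1\times\PP^1$ let
$$V=\cO\oplus\cO(2,-2)\oplus\cO(-2,-2).$$
Then $\Ext^1(V,V)$ has dimension $9$ and $\Ext^2(V,V)=H^2(Y,\cO(-2,-2))=k$. The quadratic obstruction to deforming $V$ is given by the Serre duality pairing
$$H^1(Y,\cO(2,-2))\times H^1(Y,\cO(-4,0))\to k,$$
so it is a quadratic form of rank $6$.

Let $X=\PP(V)$, a smooth toric fourfold. As $\cO_Y$ and $T_Y$ have no higher cohomology and $V$ is split, we have $H^i(X,T_X)\cong\Ext^i(V,V)$ for $i=1,2$. So $V$ and $X$ have the same miniversal ring in characteristic $p$. Let $R$ be the section ring of a sufficiently ample line bundle $L$ on $X$. It is a normal toric ring, hence strongly $F$-regular. Since $H^i(X,L^t)=0$ for $i>0$ and $t\ge0$, its graded deformations have the same miniversal ring again. Thus $S=k[[x_1,\dots,x_9]]/(f)$, where the quadratic part of $f$ has rank $6$. The conclusions of Theorem \ref{ci} and Corollary \ref{rank} fail for $S$.
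\end{example}

\begin{theorem}\label{cone}
Let $Y$ be a smooth connected projective variety of positive dimension over $k$, and let $L$ be an ample line bundle. Let $\widehat T$ be the completion of $T=\bigoplus_{t\ge0}H^0(Y,L^t)$ at the vertex. If $S\cong\widehat T[[y_1,\dots,y_r]]$, then $H^j(Y,\Omega^i_Y\otimes L^t)=0$ for all $i\ge0$ and $j,t>0$.
\end{theorem}

\begin{proof}
As $\widehat T$ is a retract of $S$, the composite
$$\xi'\colon\Omega_{\widehat T}\to\Omega_S\xrightarrow{\xi}\Omega_S\to\Omega_{\widehat T}$$
is a Cartier lifting on $\widehat T$. For $\omega\in\Omega_T$ homogeneous of degree $t$, let $\xi_0(\omega)$ be the component of $\xi'(\omega)$ of degree $pt$. Then $\xi_0$ is a Cartier lifting on $T$ that multiplies degrees by $p$.

Let $U$ be the complement of the vertex in $\Spec T$, and let $\pi\colon U\to Y$ be the projection. For $j>0$, the module $H^j(U,\Omega_U^i)$ is a local cohomology module of $\Omega_T^{[i]}$ at the vertex. So it vanishes in large degrees, and $\xi_0$ acts injectively on it by Lemma \ref{split}. Hence it vanishes in every positive degree. The exact sequences
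$$0\to\Omega_Y^{i+1}\otimes L^t\to(\pi_*\Omega_U^{i+1})_t\to\Omega_Y^i\otimes L^t\to0$$
now give injections $H^j(Y,\Omega_Y^i\otimes L^t)\hookrightarrow H^{j+1}(Y,\Omega_Y^{i+1}\otimes L^t)$ for $j,t>0$. The theorem follows by descending induction on $i$.
\end{proof}

This vanishing fails for smooth quadrics of dimension at least three, and for Grassmannians other than projective space, with $L$ the ample generator of the Picard group \cite[section 4]{BTLM97}.

\subsection{Characteristic zero}
To reduce modulo $p$, we need to know that a family which is versal over $\CC$ remains versal over $W(k)$.

\begin{lemma}\label{spread}
Let $R$ be a finitely generated Gorenstein $\CC$-algebra with rational singularities. Assume either that $\Gamma=0$ and $R$ has isolated singularities, or that $\Gamma=\ZZ$ and $R$ is positively graded with $R_0=\CC$. Then there are a finitely generated subring $D\subseteq\CC$ that is smooth over $\ZZ$, a flat finitely generated $D$-algebra $S_D$ with an augmentation $o\colon S_D\to D$, and a flat finitely generated graded $S_D$-algebra $\cR_D$, with the following properties.
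\begin{enumerate}
\item The base change to $\CC$, completed at $o$, is a versal deformation of $R$.
\item For every finite field $k$ and every map $D\to W(k)$, the base change to $W(k)$, completed at the closed point of $o$, is a versal deformation of a Gorenstein $F$-pure $k$-algebra.
\end{enumerate}
\end{lemma}

\begin{proof}
A versal family of finite type over $\CC$ exists by \cite{Elk73} in the first case and by \cite{HS04} in the second. Spread it out over a ring $D$, and put $R_D=\cR_D\otimes_{S_D,o}D$. We may invert finitely many nonzero elements of $D$. So we may assume that $D$ is smooth, that the stated flatness holds, and that the closed fibers of $R_D$ are Gorenstein. By \cite{Har98, MS97} we may also assume that these fibers are $F$-rational, hence $F$-pure.

For a map from $D$ to a field $K$, the Kodaira--Spencer map of cotangent complexes induces maps
$$\theta^i_K\colon\Ext^i_{S_D}(\mathbb{L}_{S_D/D},K)\to\Ext^{i+1}_{R_D}(\mathbb{L}_{R_D/D},R_D\otimes_DK)_0\qquad(i=0,1).$$
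Take $K=\CC$ in case (1) and $K=k$ in case (2). Since $S_D$ and $R_D$ are flat over $D$, these are also the Kodaira--Spencer maps of the base changed family. The map $\theta^0_K$ is the map on tangent spaces. The map $\theta_K^1$ sends the obstruction to lifting a map from the base across a small extension to the obstruction to lifting the induced deformation \cite[III.2]{Ill71}. By the standard criterion for versality, the completed family is versal if and only if $\theta_K^0$ is surjective and $\theta_K^1$ is injective.

Both cotangent complexes are represented by bounded above complexes of finitely generated free modules, over $S_D$ and $R_D$ respectively. Apply generic freeness in the form of \cite[Lemma 8.1]{HR74}. After localizing $D$, the modules above and the kernels and cokernels of the $\theta^i_K$ are obtained by base change from projective $D$-modules. So the criterion holds for every $K$, because it holds for $K=\CC$.
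\end{proof}

\begin{theorem}\label{zero}
Let $S$ be a versal deformation ring of an isolated Gorenstein canonical singularity over $\CC$, or a versal $\mathbb{Q}$-Gorenstein deformation ring of a klt Fano variety $X$ over $\CC$.
\begin{enumerate}
\item If $S$ is a complete intersection that is regular in codimension three, then $S$ is regular.
\item If $S$ is a power series ring over the completed section ring of a smooth polarized variety $(Y,L)$, then $H^j(Y,\Omega_Y^i\otimes L^t)=0$ for all $i\ge0$ and $j,t>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
In the first case, let $R$ be the coordinate ring of an affine neighborhood with no other singular point. It has rational singularities.

In the second case we may assume that $\dim X\ge2$. Let $R=\bigoplus_{m\ge0}H^0(X,-mK_X)$. This ring has rational singularities and is Gorenstein, with $\omega_R\cong R(-1)$. We recall why its graded deformations correspond to the $\mathbb{Q}$-Gorenstein deformations of $X$ (compare \cite{AH11}). These are the deformations for which all reflexive powers of the relative dualizing sheaf are flat and commute with base change. The anticanonical ring of such a deformation is a graded deformation of $R$, since $H^1(X,-mK_X)=0$ for $m\ge0$. Conversely, a graded deformation $B$ over $A$ has $\omega_{B/A}\cong B(-1)$. So the flat sheaves $\cO(m)$ on $\Proj B$ are the reflexive powers $\omega^{[-m]}$. These constructions are inverse to each other up to the scaling automorphisms of $B$, and the two deformation problems have the same versal rings.

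In both cases Lemma \ref{spread} applies to $R$. After adjoining power series variables to $S$ and polynomial variables to $S_D$, we may assume that $S$ is the completion of $S_D\otimes_D\CC$ at $o$. Since $D$ is smooth over $\ZZ$, each closed point $D\to k$ lifts to $D\to W(k)$. So Theorems \ref{ci} and \ref{cone} apply to the completion $S_k$ of $S_D\otimes_Dk$ at $o$.

(1) Suppose that $S$ is singular. Near $o$, the scheme $\Spec(S_D\otimes_D\CC)$ is a local complete intersection. Its nonsmooth locus has codimension at least four and contains $o$. These properties hold for the fibers over a dense open subset of $\Spec D$. This contradicts Theorem \ref{ci}.

(2) By Artin approximation \cite{Art69}, the point $o$ and the origin of the product of the cone with an affine space have a common \'etale neighborhood. Enlarge $D$ and spread out this neighborhood together with $(Y,L)$. For a general closed point of $\Spec D$, the ring $S_k$ is then a power series ring over the completed section ring of $(Y_k,L_k)$. Theorem \ref{cone} gives the vanishing on $Y_k$, and semicontinuity gives it on $Y$.
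\end{proof}

The versal rings of the moduli stack of K-semistable Fano varieties are versal $\mathbb{Q}$-Gorenstein deformation rings \cite{KP21}. We therefore obtain:

\begin{corollary}
If the moduli stack of K-semistable Fano varieties is, near some point, a local complete intersection that is smooth in codimension three, then it is smooth at that point.
\end{corollary}

\end{document}
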